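\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3cm,bottom=3cm,left=3.5cm,right=3.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ur}{\underline{\mathbf{R}}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}

\title[Border rank polynomially beyond the catalecticant bound]{Explicit polynomials of odd degree with border rank polynomially beyond the catalecticant bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gesmundo and Landsberg gave explicit polynomials of degree $2k+1$ in $n$ variables whose Waring border rank exceeds the catalecticant bound $\binom{n+k-1}{k}$ by an additive term. No linear flattening can certify more than twice that bound. For every $k\geq1$ we give explicit polynomials of degree $2k+1$ with border rank at least $n^{\sigma_k-o(1)}$, where $\sigma_k=2k^2/\sqrt{4k^2-1}>k+\frac1{8k}$. The proof applies the recently constructed Euclidean spectral points to the three-point function of a free boson. We also show that no planar spectral point of this kind gives a larger exponent.
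\end{abstract}

\maketitle

\section{Introduction}

Write $S^d\CC^n$ for the space of forms of degree $d$ in $n$ variables. The \emph{Waring border rank} $\ur_S(p)$ of a form $p$ is the least $r$ for which $p$ is a limit of sums of $r$ powers of linear forms. The \emph{border rank} $\ur(T)$ of a tensor is defined in the same way, with rank one tensors in place of powers. Throughout, $k$ is fixed, and a sequence of forms is \emph{explicit} if it has integer coefficients which can be listed in time polynomial in $n$.

A general form of degree $2k+1$ has border rank of order $n^{2k}$ \cite{AH}. For a given form, the classical lower bound is the rank of a catalecticant, that is, the dimension of a space of partial derivatives. This bound never exceeds $\binom{n+k-1}{k}$. Gesmundo and Landsberg \cite{GL} applied the Koszul flattenings of \cite{LO} to $(x_1+\cdots+x_n)(x_1^2+\cdots+x_n^2)^k$, and obtained an explicit sequence with border rank at least $\binom{n+k-1}{k}+q-1$ for any $q<n/2$.

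Better flattenings can gain only a constant factor. Lower bounds obtained from a matrix depending linearly on $p$ also hold for cactus rank \cite{Gal,Buc}, and every form of degree $2k+1$ has cactus rank at most $2\binom{n+k-1}{k}$ \cite{BR}. See \cite{EGOW} for an independent form of this barrier. We pass it by a power of $n$ in every odd degree.

Let $\ba=(a_1,a_2,\dots)$, $\bb$ and $\bc$ be sequences of variables, the $r$-th variable of each having weight $r$. The monomials $\ba^\lambda$ of weight $E$ are indexed by the partitions $\lambda$ of $E$. Let $\Lambda_E$ be their span, and let $\Lambda_{\leq E}=\Lambda_0\oplus\cdots\oplus\Lambda_E$. By \cite{HR}, both spaces have dimension $\exp((\kappa+o(1))\sqrt E)$, where $\kappa=\pi\sqrt{2/3}$. Consider the bilinear forms
\[
\alpha(\ba,\bb)=\sum_{r,s\geq1} r\binom{-r-1}{s-1}a_rb_s,\qquad
\beta(\bb,\bc)=\sum_{r,s\geq1} s\binom{s-1}{r-1}b_rc_s,\qquad
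\gamma(\ba,\bc)=\sum_{r\geq1} r\,a_rc_r .
\]

\begin{definition}\label{def}
The \emph{vertex tensor} $V(E_1,E_2,E_3)\in\Lambda_{E_1}\otimes\Lambda_{E_2}\otimes\Lambda_{\leq E_3}$ is the part of
\[
\mathcal V=\exp\bigl(\alpha(\ba,\bb)+\beta(\bb,\bc)+\gamma(\ba,\bc)\bigr)
\]
of weight $E_1$ in $\ba$, weight $E_2$ in $\bb$, and weight at most $E_3$ in $\bc$. Let $v_{\lambda\mu\nu}$ be the value at the origin of $\partial_{\ba}^\lambda\partial_{\bb}^\mu\partial_{\bc}^\nu\mathcal V$.

Given $k$ and $M$, let $m$ be the least integer with $m\geq\dim\Lambda_{\leq M}$ and $m^k\geq\dim\Lambda_{k^2M}$. Number the partitions $\lambda$ of $k^2M$ from $0$, in lexicographic order, and let $\lambda[1],\dots,\lambda[k]$ be the base $m$ digits of the number of $\lambda$. Number the partitions $\nu$ of size at most $M$ from $0$ as well. Define
\[
p_{k,M}=\sum_{|\lambda|=|\mu|=k^2M}\ \sum_{|\nu|\leq M} v_{\lambda\mu\nu}\;
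x_{1,\lambda[1]}\cdots x_{k,\lambda[k]}\;y_{1,\mu[1]}\cdots y_{k,\mu[k]}\;z_\nu .
\]
This is a form of degree $2k+1$ in $2k+1$ groups of $m$ variables.
\end{definition}

\begin{theorem}\label{main}
Fix $k\geq1$, and let $n=(2k+1)m$. The forms $p_{k,M}\in S^{2k+1}\CC^n$ are explicit, and as $M\to\infty$,
\[
\ur_S(p_{k,M})\geq n^{\sigma_k-o(1)},\qquad\text{where}\quad \sigma_k=\frac{2k^2}{\sqrt{4k^2-1}}>k+\frac1{8k}.
\]
\end{theorem}

The exponents in degrees $3$, $5$, $7$ are $1.154\ldots$, $2.065\ldots$, $3.042\ldots$. Consecutive values of $\log n$ have ratio tending to $1$, so adding unused variables gives the same bound for all $n$.

The number $\sigma_k$ is the diameter of the circle circumscribed about a triangle with sides $k,k,1$. Theorem \ref{main} is deduced from the corresponding case of the following result.

\begin{theorem}\label{three}
Let $w_1,w_2,w_3$ be the sides of an acute triangle with circumdiameter $\rho$. Put $E_i=\lceil w_i^2M\rceil$ and $N=e^{\kappa\sqrt M}$. As $M\to\infty$, the factors of $V(E_1,E_2,E_3)$ have dimensions $N^{w_i+o(1)}$, and
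\[
\ur\bigl(V(E_1,E_2,E_3)\bigr)\geq N^{\rho-o(1)}.
\]
\end{theorem}

Since the triangle is acute, $\rho>\max w_i$.

\subsection*{Additional results}
Proposition \ref{limit} determines the reach of the method. For tensors in $(\CC^n)^{\otimes d}$, the planar spectral points used here cannot give an exponent above $\sigma_k$ when $d=2k+1$, or above $k$ when $d=2k$. In particular we obtain nothing in even degree, and our bounds remain far below the generic border rank.

\subsection*{Related work}
The lower bound mechanism is not ours. It is the existence of Euclidean spectral points, proved in \cite{ETG} and stated below as Theorem \ref{prices}. The same work contains a crossing identity built from free fermions, which Zhu, Ren and Liu develop in \cite[Lemma 2.3]{ZRL}. Proposition \ref{cross} is a bosonic version of that identity, and Step 1 of the proof of Theorem \ref{three} follows \cite[Lemma 2.1]{ZRL}. The series $\mathcal V$ is the classical three-point function of the Heisenberg vertex algebra; see \cite{Kac} for background.

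What we add is a closed formula for the tensor occurring inside the crossing, a lower bound for that single tensor in every acute format, the application to forms, and Proposition \ref{limit}. We have used \cite{ETG} only through the account in \cite{ZRL}. Superlinear bounds in order three are a natural outcome of that work, and we claim no priority for the exponent $2/\sqrt3$ in degree three. Other recent approaches to the flattening barrier are in \cite{DM,Lov}. We know of no earlier explicit forms of fixed odd degree at least five shown to exceed $\binom{n+k-1}{k}$ by a power of $n$.

\section{A crossing identity}

For a scalar $t$, write $t*\ba=(ta_1,t^2a_2,t^3a_3,\dots)$. Brackets such as $[\,\cdot\,]_{E_1,E_2}$ denote the component of the indicated weights. Let $\ba'$ and $\bb'$ be two further sequences of variables, and set
\[
\Omega=\bigl[e^{\gamma(\ba,\ba')}\bigr]_{E_1,E_1}\cdot\bigl[e^{\alpha(\bb,\bb')}\bigr]_{E_2,E_2}.
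\]
We regard $\Omega$ as a tensor with four factors, named $\ba,\bb,\ba',\bb'$.

\begin{lemma}\label{nondeg}
The two brackets in $\Omega$ are matrices of full rank, in $\Lambda_{E_1}\otimes\Lambda_{E_1}$ and in $\Lambda_{E_2}\otimes\Lambda_{E_2}$.
\end{lemma}

\begin{proof}
The first is diagonal with nonzero entries. For the second, note that
\begin{equation}\label{coef}
r\binom{-r-1}{s-1}=(-1)^{s-1}\frac{(r+s-1)!}{(r-1)!\,(s-1)!}
=(-1)^{s-1}\int_0^\infty\frac{t^{r-1}}{(r-1)!}\,\frac{t^{s-1}}{(s-1)!}\,te^{-t}\,dt .
\end{equation}
After changing the sign of $b'_s$ for even $s$, the matrix of $\alpha$ on the variables of weight at most $E_2$ is therefore positive definite. The coefficient matrix of $\alpha^j/j!$ on monomials of degree $j$ is then positive definite as well, being congruent to that of $(\sum_r b_rb'_r)^j/j!$. The bracket is a principal submatrix of the direct sum of these matrices for $j\leq E_2$.
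\end{proof}

\begin{proposition}\label{cross}
Let $0\leq E_3\leq 2E_1+2E_2$. Then $\Omega=X+Y$, where:
\begin{enumerate}
\item $X$ is obtained from $V(E_1,E_2,E_3)$ by applying to its third factor a linear map $\Lambda_{\leq E_3}\to\Lambda_{E_1}\otimes\Lambda_{E_2}$, whose outputs are the factors $\ba',\bb'$;
\item $Y$, as a matrix with rows indexed by $(\ba,\bb')$ and columns by $(\ba',\bb)$, has rank at most $\dim\Lambda_{\leq 2E_1+2E_2-E_3}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x$ be a parameter, let $y=1-x$, and put
\begin{align*}
Q_x(\ba,\bb,\ba',\bb')={}&\alpha(x^{-1}*\ba,\,x^{-1}*\bb)+\alpha(\ba,\bb')+\alpha(y^{-1}*\bb,\,y^{-1}*\bb')\\
&+\gamma(\ba,\ba')+\beta(x^{-1}*\bb,\,x*\ba')+\beta(\bb',\ba').
\end{align*}
Let $\Phi(x)=[e^{Q_x}]_{E_1,E_2,E_1,E_2}$. Its entries are Laurent polynomials in $x$ and $y$. We expand it at $1$, $0$ and $\infty$.

\emph{At $x=1$.} The pole order of a term of $e^{Q_x}$ is the total weight of the variables it takes from the third summand of $Q_x$. In $\Phi$ this is at most $2E_2$. Equality holds exactly when all variables from $\bb$ and $\bb'$ come from that summand, in which case the other variables come from $\gamma(\ba,\ba')$. Hence
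\[
\Psi(x)=x^{E_1+E_2}(1-x)^{2E_2}\Phi(x)
\]
is regular at $1$, and $\Psi(1)=\Omega$.

\emph{At $x=0$.} Compare the coefficients of $z^{r-1}w^{s-1}$ in
\[
(1+w-x-z)^{-2}=\sum_{j\geq1}j(x+z)^{j-1}(1+w)^{-j-1}
\]
and multiply by $x^r$. This gives
\begin{equation}\label{binom}
r\binom{-r-1}{s-1}\frac{x^r}{(1-x)^{r+s}}=\sum_{j\geq1}j\binom{j-1}{r-1}\binom{-j-1}{s-1}x^j .
\end{equation}
Introduce the linear forms
\[
f_j(\ba,\bb)=a_j+\sum_{r\geq1}\binom{j-1}{r-1}b_r,\qquad
g_j(\ba,\bb)=a_j+\sum_{s\geq1}\binom{-j-1}{s-1}b_s .
\]
Then
\begin{equation}\label{zero}
Q_x(x*\ba,\,x*\bb,\,\ba',\bb')=\alpha(\ba,\bb)+\beta(\bb',\ba')+\sum_{j\geq1}jx^jf_j(\ba,\bb)\,g_j(\ba',\bb').
\end{equation}
Indeed, the terms in $b_rb'_s$ agree by \eqref{binom}, and all other terms agree by definition.

We have $\beta(\bb,\bc)+\gamma(\ba,\bc)=\sum_j jc_jf_j(\ba,\bb)$. So the exponential of \eqref{zero} is obtained from $\mathcal V$ by substituting $x^jg_j(\ba',\bb')$ for $c_j$ and multiplying by $e^{\beta(\bb',\ba')}$. Write $G_\nu\in\Lambda_{E_1}\otimes\Lambda_{E_2}$ for the coefficient of $\bc^\nu$ in the part of $\mathcal V$ of weights $E_1,E_2$ in $\ba,\bb$. Taking components, we obtain
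\begin{equation}\label{exp0}
x^{E_1+E_2}\Phi(x)=\sum_\nu x^{|\nu|}\,G_\nu(\ba,\bb)\,G'_\nu(\ba',\bb'),
\end{equation}
for certain $G'_\nu\in\Lambda_{E_1}\otimes\Lambda_{E_2}$ independent of $x$.

\emph{At $x=\infty$.} Replace $x$ by $x^{-1}$ in \eqref{binom}. By \eqref{coef}, the left side becomes $s\binom{-s-1}{r-1}x^s(1-x)^{-r-s}$, which is the coefficient of $b_sb'_r$ in $Q_x(\ba,x*\bb,x^{-1}*\ba',\bb')$. Comparing the remaining terms as before,
\[
Q_x(\ba,\,x*\bb,\,x^{-1}*\ba',\,\bb')=\alpha(\ba,\bb')+\beta(\bb,\ba')+\sum_{j\geq1}jx^{-j}f_j(\ba,\bb')\,g_j(\ba',\bb).
\]
Therefore
\begin{equation}\label{expinf}
x^{E_2-E_1}\Phi(x)=\sum_\nu x^{-|\nu|}\,G_\nu(\ba,\bb')\,G'_\nu(\ba',\bb).
\end{equation}

By \eqref{exp0}, $\Psi$ is regular at $0$, so it is a polynomial $\sum_i\Psi_ix^i$. Moreover
\[
\Psi(x)=x^{2E_1+2E_2}(x^{-1}-1)^{2E_2}\cdot x^{E_2-E_1}\Phi(x).
\]
Thus $\Psi_i$ is a linear combination of the products in \eqref{exp0} with $|\nu|\leq i$. It is also a linear combination of the products in \eqref{expinf} with $|\nu|\leq 2E_1+2E_2-i$. Take $X=\sum_{i\leq E_3}\Psi_i$ and $Y=\sum_{i>E_3}\Psi_i$. Since $V(E_1,E_2,E_3)=\sum_{|\nu|\leq E_3}G_\nu\bc^\nu$, both assertions follow.
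\end{proof}

\section{Two auxiliary results}

A \emph{spectral point} on a finite set of parties \cite{Str} is a nonnegative function $F$ on tensors with one factor for each party, with the following properties. It satisfies $F(0)=0$ and $F(1)=1$. It is additive under direct sums and multiplicative under Kronecker products. It does not increase when linear maps are applied to the factors.

We \emph{place} a tensor by assigning a point of $\RR^2$ to each of its factors. If all these points lie in a finite set $S$, we view the tensor as having parties $S$: factors at the same point are grouped, and unused points receive a one-dimensional factor. Let $\Delta(S)$ be half the perimeter of the convex hull of $S$. For a segment, this means its length.

We use the planar case, over $\CC$, of the following result. In the plane, the normalized Gaussian mean width of \cite{ZRL} equals $\Delta$ by Cauchy's formula.

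\begin{theorem}[{\cite[Theorems 1.1 and 5.3]{ETG}, as stated in \cite[\S2.2]{ZRL}}]\label{prices}
There is a function $H$ on placed tensors, called the \emph{price}, with values in $\RR\cup\{-\infty\}$, such that:
\begin{enumerate}
\item for every finite set $S\subset\RR^2$ with at least two points, there is a spectral point $F_S$ with $H(T)=\Delta(S)\log F_S(T)$ for all tensors $T$ placed in $S$;
\item the tensor $\sum_{i=1}^Le_i\otimes e_i$, placed at $P$ and $P'$, has price $|P-P'|\log L$.
\end{enumerate}
\end{theorem}

In particular, prices add under products and do not increase under linear maps applied at single points. We record three further standard consequences.

\begin{lemma}\label{rules}
\begin{enumerate}
\item If $X$ and $Y$ lie in the same space and are placed in $S$, then $H(X+Y)\leq\max\{H(X),H(Y)\}+\Delta(S)\log2$.
\item Moving a factor of dimension $L$ from $P$ to $P'$ raises the price by at most $|P-P'|\log L$.
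\item If $T$ is placed in $S$, then $H(T)\leq\Delta(S)\log\ur(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), $X+Y$ is the image of $X\oplus Y$ under linear maps on the factors. For (2), multiply the tensor by $\sum_{i\leq L}e_i\otimes e_i$ placed at $P,P'$, and contract at $P$. For (3), a spectral point is at most the tensor rank. The $j$-th Kronecker power of $T$ has rank at most $\ur(T)^j$ times a polynomial in $j$ \cite[Ch.~15]{BCS}. Take $j$-th roots and let $j\to\infty$.
\end{proof}

The second auxiliary result chooses the placement.

\begin{lemma}\label{incenter}
Let $w_1,w_2,w_3$ be the sides of an acute triangle with circumdiameter $\rho$. There are distinct nonzero points $P_1,P_2,P_3\in\RR^2$ with
\[
\sum_i w_i\frac{P_i}{|P_i|}=0\qquad\text{and}\qquad\sum_iw_i|P_i|=\rho\,\Delta(\{P_1,P_2,P_3\}).
\]
\end{lemma}

\begin{proof}
Read indices modulo $3$. Put the circumcenter at the origin and the vertices at $\frac\rho2\varepsilon_i$, where $|\varepsilon_i|=1$. Label them so that $\xi_i=\frac\rho2(\varepsilon_{i-1}-\varepsilon_i)$ has length $w_i$. Since the triangle is acute, $\sum s_i\varepsilon_i=0$ for some $s_i>0$. Hence there is a triangle with $P_{i+1}-P_i=s_i\varepsilon_i$. Translate it so that its incenter is the origin.

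Its sides leave $P_i$ in the directions $\varepsilon_i$ and $-\varepsilon_{i-1}$. The inner bisector at $P_i$ therefore has direction $-\xi_i$, and $P_i$ is a positive multiple of $\xi_i$. The first identity is now $\sum\xi_i=0$. For the second,
\[
\sum_iw_i|P_i|=\sum_i\langle\xi_i,P_i\rangle=\frac\rho2\sum_i\langle\varepsilon_i,P_{i+1}-P_i\rangle=\frac\rho2\sum_is_i .\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{three}}

\begin{proof}[Proof of Theorem \ref{three}]
The dimensions follow from the Hardy--Ramanujan estimate. Write $V=V(E_1,E_2,E_3)$. Choose $w_3'<w_3$ so that the triangle with sides $w_1,w_2,w_3'$ is still acute, and let $\rho'$ be its circumdiameter. Apply Lemma \ref{incenter} to this triangle, and put $U_i=P_i/|P_i|$. Then
\begin{equation}\label{balance}
w_1U_1+w_2U_2=-w_3'U_3 .
\end{equation}
Let $\eta=\sqrt{2w_1^2+2w_2^2-w_3^2}$. By the parallelogram law,
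\begin{equation}\label{gap}
|w_1U_1-w_2U_2|^2=2w_1^2+2w_2^2-w_3'^{\,2}>\eta^2 .
\end{equation}
For large $M$, Proposition \ref{cross} gives $\Omega=X+Y$, where the rank of $Y$ in assertion (2) is at most $N^{\eta+o(1)}$.

Fix $R>0$. Place the factors $\ba,\bb,\ba',\bb'$ at $P_1$, $P_2$, $-RU_1$, $-RU_2$ respectively. By Lemma \ref{nondeg} and Theorem \ref{prices}(2),
\[
H(\Omega)=(h_0+o(1))\log N,\qquad h_0=w_1(|P_1|+R)+w_2(|P_2|+R).
\]
Here and in Steps 1 and 2, $o(1)$ refers to $M\to\infty$ with all points fixed.

\medskip
\textbf{Step 1: $X$ has at least the price of $\Omega$.}
Let $\zeta$ be the unit vector in the direction of $w_1U_1-w_2U_2$, and let $t>0$. Start from $\sum_{i\leq L}e_i\otimes e_i$, placed at $t\zeta$ and $-t\zeta$, where $L\leq N^{\eta+o(1)}$ is the rank bound for $Y$. Linear maps at these two points turn it into $Y$, with $\ba,\bb'$ at $t\zeta$ and $\ba',\bb$ at $-t\zeta$. Now move the four factors to their assigned positions. By Lemma \ref{rules}(2), $H(Y)\leq(h(t)+o(1))\log N$, where
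\[
h(t)=2\eta t+w_1|P_1-t\zeta|+w_1|RU_1-t\zeta|+w_2|P_2+t\zeta|+w_2|RU_2+t\zeta| .
\]
We have $h(0)=h_0$, and by \eqref{gap},
\[
h'(0)=2\eta-2|w_1U_1-w_2U_2|<0 .
\]
Fix $t>0$ with $h(t)<h_0$. The error term in Lemma \ref{rules}(1) does not depend on $M$, so the maximum there must be attained by $X$ for large $M$. Hence
\[
H(X)\geq(h_0-o(1))\log N .
\]

\medskip
\textbf{Step 2: the price of $V$.}
Place the three factors of $V$ at $P_1,P_2,P_3$. By Proposition \ref{cross}(1), a linear map at $P_3$ turns $V$ into $X$, with $\ba'$ and $\bb'$ both at $P_3$. Moving these two factors to $-RU_1$ and $-RU_2$ gives
\[
H(X)\leq H(V)+\bigl(w_1|P_3+RU_1|+w_2|P_3+RU_2|+o(1)\bigr)\log N .
\]
Together with Step 1, this yields
\[
\liminf_{M\to\infty}\frac{H(V)}{\log N}\geq\sum_{i=1}^2w_i\bigl(|P_i|+R-|P_3+RU_i|\bigr).
\]

\medskip
\textbf{Step 3: passage to the limit.}
The left side does not depend on $R$. As $R\to\infty$, we have $|P_3+RU_i|-R\to\langle P_3,U_i\rangle$. By \eqref{balance} and Lemma \ref{incenter}, the right side tends to
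\[
w_1|P_1|+w_2|P_2|+w_3'|P_3|=\rho'\Delta(\{P_1,P_2,P_3\}).
\]
Lemma \ref{rules}(3) now gives $\ur(V)\geq N^{\rho'-o(1)}$. Finally, $\rho'\to\rho$ as $w_3'\to w_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $(w_1,w_2,w_3)=(k,k,1)$. This triangle is acute, with circumdiameter
\[
\frac{k^2}{\sqrt{k^2-1/4}}=\sigma_k=k\Bigl(1-\frac1{4k^2}\Bigr)^{-1/2}>k+\frac1{8k}.
\]
With $N=e^{\kappa\sqrt M}$, we have $m=N^{1+o(1)}$, and hence $n=N^{1+o(1)}$.

Consider the linear projection of $S^{2k+1}\CC^n$ onto the forms which are linear in each of the $2k+1$ groups of variables. View its target as
\[
(\CC^m)^{\otimes k}\otimes(\CC^m)^{\otimes k}\otimes\CC^m .
\]
The projection sends a power of a linear form to a tensor of rank at most one. It sends $p_{k,M}$ to the array $(v_{\lambda\mu\nu})$, padded with zeros. This array is $V(k^2M,k^2M,M)$ with its basis vectors rescaled by products of factorials. So Theorem \ref{three} gives
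\[
\ur_S(p_{k,M})\geq\ur\bigl(V(k^2M,k^2M,M)\bigr)\geq n^{\sigma_k-o(1)} .
\]

It remains to check explicitness. The number $v_{\lambda\mu\nu}$ is a sum, over the perfect matchings of the parts of $\lambda,\mu,\nu$, of products of coefficients of $\alpha,\beta,\gamma$. It is therefore an integer with $O(M\log M)$ bits, and $M=O(\log^2n)$. All these numbers are found by expanding the exponential $\mathcal V$ modulo monomials of weight greater than $k^2M$ in one of $\ba,\bb,\bc$. This takes $O(M)$ multiplications in a ring of dimension $n^{3k+o(1)}$, on rational numbers of polylogarithmic length.
\end{proof}

\begin{remark}
The lower bound on $V$ is the value of a spectral point, so it also bounds the asymptotic rank of $V$. Consequently, for each $\epsilon>0$ the exponent $\sigma_k-\epsilon$ is already attained by the forms built in the same way from the Kronecker powers of one fixed vertex tensor.
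\end{remark}

\section{The limits of planar prices}

The proof above groups the $2k+1$ factors at three points. One might hope to do better with more points. In the plane this is impossible, whatever the tensor.

\begin{proposition}\label{limit}
Let $T\in(\CC^n)^{\otimes d}$, and place its factors at points $P_1,\dots,P_d\in\RR^2$, not all equal. Let $S$ be the set of these points. Then $F_S(T)\leq n^{k}$ if $d=2k$, and $F_S(T)\leq n^{\sigma_k}$ if $d=2k+1$.
\end{proposition}

\begin{proof}
Let $O$ minimize $\ell=\sum_i|P_i-O|$. A tensor with all its factors at $O$ is a linear image of the scalar $1$, so its price is at most $0$. By Lemma \ref{rules}(2), $H(T)\leq\ell\log n$. We must bound $\ell/\Delta(S)$.

By minimality of $O$, there are vectors $\xi_i$ with
\[
|\xi_i|\leq1,\qquad \sum_i\xi_i=0,\qquad \langle\xi_i,P_i-O\rangle=|P_i-O| .
\]
Discard those equal to zero, and order the others by argument. Their partial sums $q_i$ are the vertices of a closed polygon with at most $d$ edges, each of length at most $1$. Suppose that this polygon lies in a disk with center $q$ and diameter $\rho$.

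Choose a point $\bar P_i$ of the convex hull of $S$ maximizing $\langle\xi_i,\cdot\rangle$, with the same choice for equal directions. These points occur in cyclic order on the boundary, so $\sum_i|\bar P_i-\bar P_{i+1}|\leq2\Delta(S)$. Summing by parts,
\[
\ell=\sum_i\langle\xi_i,P_i\rangle\leq\sum_i\langle q_i-q_{i-1},\bar P_i\rangle=\sum_i\langle q_i-q,\bar P_i-\bar P_{i+1}\rangle\leq\rho\,\Delta(S).
\]
It remains to find a small disk.

If $d=2k$, take two points dividing the polygon into arcs of equal length. The disk of diameter $k$ centered at their midpoint contains the polygon.

Let $d=2k+1$. By Helly's theorem, it suffices to enclose any three vertices in a disk of diameter $\sigma_k$. They divide the polygon into paths with at most $a\geq b\geq c$ edges, where $a+b+c=2k+1$. If $b+c\leq k$, they lie on a path of length at most $k$, hence in a disk of diameter $k$.

Otherwise $a\leq k$, and $a,b,c$ are the sides of a triangle. The squared radius of the smallest disk containing three points $z_1,z_2,z_3$ is the maximum of $\sum_{i<j}t_it_j|z_i-z_j|^2$ over probability vectors $t$. It is therefore monotone in the distances, and it suffices to enclose the triangle with sides $a,b,c$.

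If this triangle is not acute, diameter $a\leq k$ suffices. If it is acute, its circumdiameter is less than $s-r$, by a classical inequality, where $s=k+\frac12$ is its semiperimeter and $r$ its inradius. When $b\leq k-1$,
\[
r^2=\frac{(s-a)(s-b)(s-c)}{s}\geq\frac12\cdot\frac32\cdot\frac13=\frac14 ,
\]
so the circumdiameter is less than $k$. The only remaining triangle has sides $k,k,1$, and its circumdiameter is $\sigma_k$.
\end{proof}

\begin{question}
Is there an explicit sequence of quartics in $n$ variables with Waring border rank at least $n^{2+\epsilon}$, for some fixed $\epsilon>0$?
\end{question}

\end{document}
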